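\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\newcommand{\h}{\mathfrak{h}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{On Stochastic Unravellings of Arbitrary Completely Positive Semigroups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quantum Dynamical Semigroups, Completely Positive Cocycles, Continuous Observation, Product Systems.}

\begin{abstract}
It is proved that every strongly continuous semigroup of completely positive (CP) contractions of the trace class is the mean of a semigroup of random operators, and hence of a Markov process of pure states. Nothing is assumed about the generator, so that semigroups without a Lindblad form, including those of type III, are covered. The same is proved for every continuous convolution semigroup of instruments. The random operators are realised as a cocycle on a space of classical records, and it is deduced that every Arveson product system is a subsystem of one with a factorising maximal abelian algebra. It is also shown that a generic Markov semigroup in infinite dimension has exactly one such unravelling, which then determines all of its stationary continuous observations.
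\end{abstract}

\maketitle

\section{Random Operators and the Existence of Unravellings.}

In the theory of quantum filtering \cite{Be92} an irreversible evolution arises by averaging a cocycle of CP maps $\phi_t(\omega)$ over the records $\omega$ of a continuous observation. The observation is complete when $\phi_t(\omega,X)=F_t(\omega)^\dagger XF_t(\omega)$. Pure states then remain pure, and $F$ is said to unravel the mean evolution. Belavkin \cite{Be95} obtained such an $F$ from a linear stochastic equation, whose coefficients come from the Lindblad structure of a bounded stochastic generator; see \cite{LW} for the general bounded theory. Stochastic equations also unravel semigroups with unbounded generators of the standard Lindblad form \cite{BH,Ho}.

There are, however, semigroups which are not of this form \cite{SHW}. The type III examples of Powers \cite{Po} do not even dominate a ``no-event'' evolution $\rho\mapsto C_t\rho C_t^\dagger$, which is the starting point of these constructions and also of the dilations by abstract quantum noise \cite{Sk}. The description of all dynamical semigroups is posed as an open problem in \cite{SHW}. We shall prove that the stochastic representation, unlike the Lindblad form, holds without exception. The result describes the semigroup itself and does not give a formula for its generator.

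Let $\h$ be a separable Hilbert space. A \emph{dynamical semigroup} is a strongly continuous semigroup $T_t$ of CP trace non-increasing maps of the trace class of $\h$. It is \emph{Markov} if it preserves the trace. An \emph{instrument} on $\R^d$ is a strongly countably additive measure $B\mapsto J(B)$ with values in such maps. A stationary continuous observation with output in $\R^d$ is described \cite{BHL} by a \emph{continuous convolution semigroup} of instruments: $J_0=\delta_0\,\id$,
\begin{equation}\label{conv}
J_{s+t}(B)=\iint 1_B(y+y')\,J_t(\dd y')J_s(\dd y),\qquad
\lim_{t\downarrow0}J_t(U)\rho=\rho
\end{equation}
for every trace class $\rho$ and every neighbourhood $U$ of $0$. For $d=0$ this is a dynamical semigroup. A stochastically continuous normal CP cocycle over a Wiener or Poisson process $w$, normalised to a martingale, gives an example by $J_t(B)^*X=\mathbb{E}[1_B(w_t)\phi_t(X)]$.

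A \emph{random operator} on a standard $\sigma$-finite measure space $(\Omega,\mu)$ is a linear contraction $F:\h\to L^2(\Omega,\mu;\h)$, together with a measurable output $y:\Omega\to\R^d$. As in Skorokhod's theory \cite{Sko}, $F(\omega)\psi$ is defined almost everywhere for each $\psi$, and $F(\omega)$ need not be bounded. The instrument of $F$ is given by
\[
J(B)|\psi\rangle\langle\psi|=\int_{y\in B}|F\psi\rangle\langle F\psi|\,\dd\mu .
\]
The product $F'F$ is the random operator $\psi\mapsto F'(\omega')F(\omega)\psi$ on $(\Omega\times\Omega',\mu\times\mu')$ with the output $y+y'$. Its instrument is the convolution of those of $F$ and $F'$.

To allow for entangled initial states we let $F$ act on the first factor of $\mathcal{H}=\h\otimes\h$. Let $P$ be the projective space of $\mathcal H$, with the metric $\min_{|c|=1}\|\Phi-c\Phi'\|$ on unit vectors, and let $S=\R^d\times P$. A function $g$ on $S$ is extended to $\R^d\times\mathcal H$ by $g(x,c\Psi)=|c|^2g(x,\Psi)$. It is bounded and Lipschitz exactly when there is a least constant $L=L(g)<\infty$ such that
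\begin{gather*}
|g(x,\Psi)|\le L\|\Psi\|^2,\qquad |g(x,\Psi)-g(x',\Psi)|\le L|x-x'|\,\|\Psi\|^2,\\
|g(x,\Psi)-g(x,\Psi')|\le L\|\Psi-\Psi'\|\,(\|\Psi\|+\|\Psi'\|).
\end{gather*}
For $\Theta,\Theta'\in L^2(\Omega;\mathcal H)$ the Schwarz inequality gives
\begin{equation}\label{lip}
\int|g(y,\Theta)-g(y,\Theta')|\,\dd\mu\le L(g)\|\Theta-\Theta'\|\,(\|\Theta\|+\|\Theta'\|).
\end{equation}
The output and the posterior state are described by the transition operator
\[
\Pi_Fg(x,\Psi)=\int g(x+y,F\Psi)\,\dd\mu .
\]
It satisfies $\Pi_{F'F}=\Pi_F\Pi_{F'}$, and $L(\Pi_Fg)\le L(g)$ by \eqref{lip}. We write $F\simeq F'$ if $\Pi_F=\Pi_{F'}$. An \emph{unravelling} of $(J_t)$ is a family of random operators $F_t$, taken up to this equivalence, which have the instruments $J_t$ and satisfy
\begin{equation}\label{semi}
F_{s+t}\simeq F_tF_s,\qquad s,t\ge0 .
\end{equation}

\begin{theorem}\label{exist}
Every continuous convolution semigroup of instruments has an unravelling. The transition operators of any unravelling form a stochastically continuous sub-Markov semigroup on $S$ which does not increase $L$. In particular, every dynamical semigroup has the form
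\[
T_t|\psi\rangle\langle\psi|=\int|F_t\psi\rangle\langle F_t\psi|\,\dd\mu_t=\mathbb{E}_\psi|\psi_t\rangle\langle\psi_t| ,
\]
where $F$ satisfies \eqref{semi} and $\psi_t$ is a stochastically continuous Markov process of pure states, with weakly continuous transition kernels, which is killed only if $T$ loses trace.
\end{theorem}

The proof is by compactness, in the manner of the embedding theorems for infinitely divisible laws \cite{He} and of Tsirelson's scaling limits \cite{Ts}. The points to be established are that complete observations with a given mean form a compact set, and that their composition is continuous although the operators are unbounded.

Fix an orthonormal basis $e_i$ of $\h$ and a unit vector $\Xi=\sum_i\xi_ie_i\otimes e_i$ with all $\xi_i>0$. For $\omega\in S$ choose, in a Borel way, a unit vector $\Phi(\omega)=\sum_i\Phi_i(\omega)\otimes e_i$ in the corresponding ray. The \emph{law} of $F$ is the measure $m$ on $S$ given by $m(g)=\Pi_Fg(0,\Xi)$. The Choi measure
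\begin{equation}\label{choi}
\widehat J(B):=(J(B)\otimes\id)|\Xi\rangle\langle\Xi|=\int_{B\times P}|\Phi\rangle\langle\Phi|\,\dd m
\end{equation}
determines the instrument $J$ of $F$, and it depends weakly continuously on $m$. The metric $\beta(m,m')=\sup_{L(g)\le1}|m(g)-m'(g)|$ is equivalent to the bounded Lipschitz metric. Thus it is complete and defines weak convergence of finite measures on $S$.

\begin{lemma}\label{laws}
\textup{(a)} A finite measure $m$ on $S$ is a law if and only if
\begin{equation}\label{gram}
\Big[\int\langle\Phi_i|\Phi_k\rangle\,\dd m\Big]\le\big[\xi_i^2\delta_{ik}\big].
\end{equation}
In this case $F^me_i=\Phi_i/\xi_i$, with the first coordinate as output, defines a random operator on $(S,m)$ with law $m$. Any $F$ with law $m$ satisfies
\begin{equation}\label{fact}
F=c\cdot F^m\circ p,\qquad\text{where}\quad p=(y,[F\Xi]),\quad F\Xi=c\,\Phi(p),
\end{equation}
and $c=0$ where $F\Xi=0$. The map $f\mapsto c\cdot f\circ p$ is an isometry $L^2(m)\to L^2(\mu)$. Hence $F\simeq F'$ if and only if their laws agree, and the product $F'F$ induces an associative convolution $m*m'$ of laws.

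\textup{(b)} Every instrument is the instrument of a random operator.

\textup{(c)} A weak limit $m$ of laws $m_n$ is a law, and the transition operators satisfy $\Pi_ng\to\Pi g$ pointwise whenever $L(g)<\infty$. The convolution is jointly continuous.

\textup{(d)} A family of laws is tight if its marginals on $\R^d$ are tight and the operators $\widehat J(\R^d)$ lie in a trace norm compact set.

\textup{(e)} If $m$ has the instrument $J$, then for every law $m'$ and every $\varepsilon>0$
\begin{equation}\label{small}
\beta(m*m',m')\le\varepsilon+3\big(1-\langle\Xi|\widehat J\{|y|<\varepsilon\}\,\Xi\rangle\big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
(a) Condition \eqref{gram} says that $F^m$ is contractive on the span of the $e_i$, and $F^m\Xi=\Phi$. If $F$ has law $m$, then $p$ maps $|c|^2\mu$ to $m$ by the definition of the law. This gives the isometry. The identity $\xi_iFe_i=c\,\Phi_i(p)$ now gives \eqref{gram}, and it gives \eqref{fact} on the basis vectors and hence on $\h$. By homogeneity of $g$, \eqref{fact} implies $\Pi_F=\Pi_{F^m}$.

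(b) The trace class has the Radon--Nikodym property, so $\widehat J(\dd y)=R(y)\nu(\dd y)$ with a finite measure $\nu$ and density operators $R(y)$. For an orthonormal basis $\zeta_k$ of $\mathcal H$ put
\[
m=\nu(\dd y)\sum_k\|R(y)^{1/2}\zeta_k\|^2\,\delta_{[R(y)^{1/2}\zeta_k]} .
\]
Then \eqref{choi} holds, and \eqref{gram} holds because $J(\R^d)$ does not increase the trace.

(c) The integrands in \eqref{gram} are bounded and continuous on $S$, so $m$ is a law. If $\Psi=(I\otimes B)\Xi$ with $B$ bounded, then $F\Psi=(I\otimes B)F\Xi$, and therefore
\[
\Pi_ng(x,\Psi)=\int g\big(x+y,(I\otimes B)\Phi\big)\,\dd m_n\longrightarrow\Pi g(x,\Psi).
\]
Such $\Psi$ are dense and $L(\Pi_ng)\le L(g)$. So the convergence holds everywhere, and it is uniform on compact subsets of $S$. If also $m_n'\to m'$, then the tightness of $(m_n)$ gives $(m_n*m_n')(g)=m_n(\Pi_n'g)\to m(\Pi'g)$.

(d) Given $\varepsilon>0$, choose finite rank projections $Q_k$, $k\ge1$, such that $\operatorname{tr}\widehat J(\R^d)(I-Q_k)\le\varepsilon4^{-k}$ for the whole family. The rays with $\|(I-Q_k)\Phi\|^2\le2^{-k}$ for all $k$ form a compact set. By \eqref{choi} and Markov's inequality its complement has measure at most $\varepsilon$.

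(e) Let $F$ have law $m$. Put $b=1_{|y|<\varepsilon}\langle\Xi|F\Xi\rangle$ and $a=\int|b|^2\dd\mu$, which is the scalar product in \eqref{small}. Then $\|F\Xi-b\,\Xi\|^2\le1-a$ in $L^2$. If $L(g)\le1$, we have by \eqref{lip}
\[
|m(g)-g(0,\Xi)|\le2(1-a)^{1/2}+\Big|\int|b|^2g(y,\Xi)\,\dd\mu-g(0,\Xi)\Big|\le2(1-a)^{1/2}+\varepsilon+(1-a).
\]
Apply this with $\Pi'g$ in place of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
By (b), choose for each $n$ a law with the instrument $J_{2^{-n}}$. For $t\in2^{-n}\mathbb{N}$ let $m^n_t$ be its convolution power of order $2^nt$, which has the instrument $J_t$. For fixed dyadic $t$ all the $m^n_t$ have the same Choi measure, so they are tight by (d). Along a diagonal subsequence, $m^n_t\to m_t$ for all dyadic $t$. By (c) the $m_t$ are laws with $m_s*m_t=m_{s+t}$, and by \eqref{choi} they have the instruments $J_t$.

We show that any family with these properties extends to real $t$. The continuity in \eqref{conv} passes to $J_t(U)\otimes\id$, by contractivity and the density of product operators. So \eqref{small} gives
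\[
\sup_t\beta(m_{s+t},m_t)\to0\qquad\text{as }s\downarrow0 .
\]
Hence $t\mapsto m_t$ has a unique continuous extension to $\R_+$, and this is a convolution semigroup of laws by (c).

It remains to identify its instruments. Let dyadic $t_k$ decrease to $t$, and take any laws $l_k$ and $l$ with the instruments $J_{t_k-t}$ and $J_t$. Then $l_k*l$ has the instrument $J_{t_k}$ and tends to $l$ by \eqref{small}. Thus $\widehat J_{t_k}\to\widehat J_t$ weakly, and so $m_t=\lim m_{t_k}$ has the instrument $J_t$. The operators $F^{m_t}$ form an unravelling.

By \eqref{small} the laws of any unravelling depend continuously on $t$, and (c) gives stochastic continuity from every initial point. For $d=0$ the process $\psi_t$ is obtained by restriction to the invariant set of rays $[\psi\otimes e_1]$.
\end{proof}

Conversely, random operators which satisfy \eqref{semi}, and whose laws tend to $\delta_{(0,[\Xi])}$ as $t\downarrow0$, plainly have instruments satisfying \eqref{conv}. Thus Theorem \ref{exist} characterises dynamical semigroups as the means of continuous semigroups of random operators. For $d>0$ it says that every imperfect stationary observation can be completed without changing its output.

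\section{An Embedding Theorem for the Product System.}

From now on $d=0$ and $T$ is Markov. Relation \eqref{semi} is an identity in law, and we wish to realise it as a cocycle identity on a space of records. One cannot require a reference probability with independent increments, as in \cite{Be95}. Indeed, suppose that the $\mu_t$ are probabilities with $\mu_{s+t}=\mu_s\times\mu_t$, that $F_{s+t}=F_tF_s$, and that $F_t\psi\to\psi$ in $L^2$ as $t\downarrow0$. Then $C_t=\int F_t\,\dd\mu_t$ is a strongly continuous semigroup and $T_t-C_t\cdot C_t^\dagger$ is CP, which is impossible in type III. The increments can only be independent up to equivalence of measures.

Continuous products of measure classes were used by Tsirelson \cite{Ts} and Liebscher \cite{Li}, and recently by Floricel \cite{Fl}, to construct Arveson product systems of types II and III. Call an Arveson system $\G$ \emph{commutative} if there are maximal abelian algebras $\mathcal A_t\subseteq\mathcal B(\G_t)$ such that $\mathcal A_{s+t}=\mathcal A_s\,\bar\otimes\,\mathcal A_t$ under the multiplication of $\G$. The $L^2$-spaces over a continuous product of measure classes have this property. The next theorem shows that the subsystems of commutative systems exhaust all Arveson systems.

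We use the following facts \cite{Ar,BM,Ma}. Hilbert spaces $K_t$ with associative isometries $K_{s+t}\to K_s\otimes K_t$ form an \emph{inclusion system}. It generates a product system, whose fibre at $t$ is the inductive limit of the spaces $K_{t_1}\otimes\dots\otimes K_{t_n}$ over the partitions $t=t_1+\dots+t_n$. Let $V_t:\mathfrak k\to\mathfrak k\otimes K_t$ be the minimal Stinespring operators of a pointwise weak* continuous semigroup of normal CP contractions of $\mathcal B(\mathfrak k)$, with $\mathfrak k$ separable. Then the $K_t$ form an inclusion system which generates the Arveson system of the semigroup, and the Borel structure of the latter is determined by products of the sections $t\mapsto(\langle a|\otimes I)V_tb$. Every Arveson system comes in this way from a Markov semigroup, and even from an $E_0$-semigroup. The conventions about complex conjugation and the order of the factors are immaterial below.

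\begin{theorem}\label{embed}
Every Arveson system is a subsystem of a commutative one. Moreover, every unravelling of a Markov semigroup can be realised on standard measure spaces $(\Omega_t,\mu_t)$ with associative identifications $\Omega_{s+t}=\Omega_s\times\Omega_t$, modulo null sets, such that $\mu_{s+t}$ is equivalent to $\mu_s\times\mu_t$ and
\begin{equation}\label{cocycle}
F_{s+t}(\omega,\omega')=c_{s,t}(\omega,\omega')\,F_t(\omega')F_s(\omega),\qquad
|c_{s,t}|^2=\frac{\dd(\mu_s\times\mu_t)}{\dd\mu_{s+t}} .
\end{equation}
\end{theorem}

\begin{proof}
Let $m_t$ be the laws of an unravelling of $T$, and put $F_t=F^{m_t}$ and $G_t=L^2(P,m_t)$. Applying \eqref{fact} to $F_tF_s$, we obtain isometries
\[
v_{s,t}:G_{s+t}\to G_s\otimes G_t,\qquad v_{s,t}f=c\cdot f\circ p,\qquad(I\otimes v_{s,t})F_{s+t}=F_tF_s .
\]
They are associative, because both ways of bracketing a triple product give the pair $(c,p)$ determined by $F_tF_sF_r\Xi$. Let $\G$ be the product system generated by $(G_t)$. The closed span $K_t\subseteq G_t$ of the functions $\langle a|F_tb\rangle$ is the minimal Stinespring space of $T_t$. So $\G$ contains the product system of $T$.

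\emph{The abelian algebras.} For a partition $\sigma=(t_1,\dots,t_n)$ of $t$ let $G_\sigma$ be the $L^2$-space of $P^\sigma=(P^n,m_{t_1}\times\dots\times m_{t_n})$. If $\sigma'$ refines $\sigma$, multiply the random operators within each interval of $\sigma$. This gives a nonsingular map $p_{\sigma\sigma'}$ from $P^{\sigma'}$ to $P^\sigma$, defined where none of these products vanishes. The connecting isometry is $f\mapsto c_{\sigma\sigma'}\cdot f\circ p_{\sigma\sigma'}$, and $c_{\sigma\sigma'}\neq0$ exactly on the domain of $p_{\sigma\sigma'}$. A product with a vanishing factor vanishes, so $p_{\sigma\sigma''}=p_{\sigma\sigma'}\circ p_{\sigma'\sigma''}$ almost everywhere, with equality of domains.

For $f\in L^\infty(P^\sigma)$ consider on each $G_{\sigma'}$ the multiplication by $f\circ p_{\sigma\sigma'}$, extended by zero. These operators are intertwined by the connecting isometries, so they define an operator $M_\sigma(f)$ on $\G_t$. Since $M_\sigma(f)=M_{\sigma'}(f\circ p_{\sigma\sigma'})$, they generate an abelian von Neumann algebra $\mathcal A_t$. The partitions of $s+t$ containing the point $s$ are cofinal, whence $\mathcal A_{s+t}=\mathcal A_s\,\bar\otimes\,\mathcal A_t$.

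The projections $q_\sigma=M_\sigma(1)$ increase to $I$, as $q_\sigma$ is the identity on $G_\sigma$. The vector $1\in G_\sigma$ is represented in $G_{\sigma'}$ by $c_{\sigma\sigma'}$. Hence the closure of $\mathcal A_t1$ contains $q_\sigma G_{\sigma'}$ for every $\sigma'$, and this vector is cyclic for $\mathcal A_tq_\sigma$. Therefore every $\mathcal A_tq_\sigma$ is maximal abelian on $q_\sigma\G_t$, and $\mathcal A_t$ is maximal abelian on $\G_t$.

\emph{Measurability.} We show that $\G$ is an Arveson system by exhibiting a CP semigroup to which it belongs. Put $\nu=\int_0^\infty e^{-r}m_r\,\dd r$ and $\mathfrak k=L^2(P,\nu)$. Extend functions $u$ on $P$ to $\mathcal H$, this time with degree one, by $u(c\,\Phi(\omega))=c\,u(\omega)$. Then $v_{s,t}u=u(F_tF_s\Xi)$. Define $V_t:\mathfrak k\to\mathfrak k\otimes G_t$ by
\[
(V_tu)(\omega,\omega')=e^{-t/2}\,u\big(F_t(\omega')\Phi(\omega)\big).
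\]
We have $\|V_tu\|^2=\int_t^\infty e^{-r}m_r(|u|^2)\,\dd r\le\|u\|^2$ and $(V_s\otimes I)V_t=(I\otimes v_{s,t})V_{s+t}$. So $X\mapsto V_t^\dagger(X\otimes I)V_t$ is a semigroup of normal CP contractions.

The functions $u(\Psi)=\langle\Theta|\Psi\rangle f([\Psi])$, with $\Theta\in\mathcal H$ and $f$ bounded and Lipschitz, are Lipschitz on $\mathcal H$. They are total in $\mathfrak k$ and in every $G_t$. Put $b_t=\langle\Xi|F_t\Xi\rangle\in G_t$. As $t\downarrow0$ we have $\|b_t\|\to1$, and $F_t\Psi-b_t\Psi\to0$ in $L^2$ for $\Psi=\Xi$. The latter follows for $\Psi=(I\otimes B)\Xi$, and then for all $\Psi$ by density. By dominated convergence $\|V_tu-u\otimes b_t\|\to0$ for the above functions $u$. Hence the semigroup is pointwise weak* continuous.

The ball $B_k$ of radius $1/k$ about $[\Xi]$ has $\nu(B_k)>0$, since $m_r\to\delta_{[\Xi]}$ as $r\downarrow0$. The slice of $e^{t/2}V_tu$ along the vector $\nu(B_k)^{-1}1_{B_k}\langle\Xi|\Phi\rangle\in\mathfrak k$ is
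\[
\frac1{\nu(B_k)}\int_{B_k}u\big(F_t(\langle\Phi|\Xi\rangle\Phi)\big)\,\dd\nu .
\]
For Lipschitz $u$ it tends in $G_t$ to $u(F_t\Xi)=u$, because $\langle\Phi|\Xi\rangle\Phi\to\Xi$ uniformly on $B_k$. So $V_t$ is a minimal Stinespring operator, and $\G$ is the Arveson system of this semigroup. Taking $u$ linear, we see that the sections $\langle a|F_tb\rangle$ are pointwise limits of Borel sections of $\G$. The product system of $T$ is therefore a Borel subsystem of $\G$. With Theorem \ref{exist} this proves the first assertion.

\emph{The records.} By the spectral theorem $\G_t=L^2(\Omega_t,\mu_t)$ and $\mathcal A_t=L^\infty(\Omega_t,\mu_t)$. The multiplication $\G_s\otimes\G_t\to\G_{s+t}$ is a unitary which identifies the maximal abelian algebras. It is thus given by an isomorphism of measure classes and a weight $c_{s,t}$ with the stated modulus. Regard $F_t$ as a map into $\h\otimes\G_t$. This does not change its law, since the inclusion $G_t\subseteq\G_t$ intertwines the multiplication by $f$ with $M_{(t)}(f)\in\mathcal A_t$. The identity $(I\otimes v_{s,t})F_{s+t}=F_tF_s$ becomes \eqref{cocycle}.
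\end{proof}

Thus every Markov semigroup is the mean of a CP cocycle $F_t^\dagger XF_t$ over a classical record, and the observation is a family of mutually commuting projective measurements on an enlarged environment. We do not decide whether the enlargement can always be avoided, that is, whether every Arveson system is itself commutative.

\section{The Uniqueness of the Unravelling for Generic Semigroups.}

A bounded Lindblad generator can be unravelled by counting as well as by diffusion, and the possible observations are described by a L\'evy--Khinchin formula \cite{BHL,Maa}. The trajectories therefore depend on the detector. We now show that in infinite dimension this freedom is exceptional in the sense of Baire category. The observations considered are, as before, stationary and without feedback.

Let $\dim\h=\infty$, and let $\mathcal Q$ be the set of Markov semigroups on $\h$ with the topology of convergence of each $T_t\rho$ in trace norm, locally uniformly in $t$. This topology is given by a complete metric. The reversible evolutions form a closed nowhere dense subset of $\mathcal Q$.

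\begin{theorem}\label{unique}
The Markov semigroups with exactly one unravelling form a dense $G_\delta$ subset of $\mathcal Q$. If $T$ is such a semigroup, with laws $m_t$, then every continuous convolution semigroup of instruments with $J_t(\R^d)=T_t$ has the form
\begin{equation}\label{post}
J_t(B)|\psi\rangle\langle\psi|=\int k_t(\omega,B)\,|F^{m_t}\psi\rangle\langle F^{m_t}\psi|\,m_t(\dd\omega)
\end{equation}
with Markov kernels $k_t$ from $P$ to $\R^d$.
\end{theorem}

We shall make the system announce each of its jumps by a signal which no complete stationary observation can erase. The signal rests on an obstruction related to the theorem of K\"ummerer and Maassen on essentially commutative dilations \cite{KM}: four coherent amplitudes can be hidden from the observer only if they lie on a circle or a line.

Fix seven points $\mathbb A=\{0,x_1,\dots,x_6\}\subset\C$, no four of which lie on a circle or a line. Let $\eta_\tau(\alpha)$ be the normalised coherent vector of one mode with amplitude $\sqrt\tau\,\alpha$.

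\begin{lemma}\label{four}
There are $\tau>0$ and $\theta<1$ with the following property. For every isometry $W$ of the one-mode Fock space into a space $L^2(\Omega,\mu)$, the set $\mathbb A$ splits into classes of at most three elements such that
\[
\int|W\eta_\tau(\alpha)|\,|W\eta_\tau(\alpha')|\,\dd\mu\le\theta
\]
whenever $\alpha$ and $\alpha'$ lie in different classes.
\end{lemma}

\begin{proof}
Let $A\subset\mathbb A$ have four elements. The continuous function
\[
z\mapsto\max_{\alpha,\alpha'\in A}\big||z+\alpha|-|z+\alpha'|\big|
\]
has no zeros, as $A$ is not on a circle. It stays away from zero at infinity, as $A$ is not on a line. So it has a lower bound $b>0$, which we choose common to all $A$.

Write $\eta_\tau(\alpha)=|0\rangle+\sqrt\tau\,\alpha|1\rangle+r_\alpha$ with $\|r_\alpha\|=O(\tau)$, and put $f_\alpha=W\eta_\tau(\alpha)$. Pointwise on $\Omega$,
\[
\max_{\alpha,\alpha'\in A}\big||f_\alpha|-|f_{\alpha'}|\big|\ge b\sqrt\tau\,\big|W|1\rangle\big|-2\sum_{\alpha\in A}|Wr_\alpha| .
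\]
Fix $\tau$, independently of $W$, so small that the left side has $L^2$-norm at least $b\sqrt\tau/2$. Put $\delta=b\sqrt\tau/72$ and $D(\alpha,\alpha')=\big\||f_\alpha|-|f_{\alpha'}|\big\|$. Then one of the six pairs in $A$ has $D\ge6\delta$.

Join two points of $\mathbb A$ if $D<\delta$, and take the connected components as classes. Each class has $D$-diameter less than $6\delta$, and hence at most three elements. For points in different classes $\int|f_\alpha||f_{\alpha'}|\,\dd\mu=1-D^2/2\le1-\delta^2/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
\emph{Reduction.} Enumerate the positive dyadic numbers as $t_k$. Let $\Delta(T)$ be the diameter of the set of unravellings of $T$ in the metric $\sum_k2^{-k}\beta(m_{t_k},m'_{t_k})$. Suppose that $T^n\to T$ and that $m^n$ unravels $T^n$. By Lemma \ref{laws}(d) a subsequence of $m^n$ converges at all dyadic times. By the proof of Theorem \ref{exist} the limit extends to an unravelling of $T$. Hence $\Delta$ is upper semicontinuous, and by Baire's theorem it is enough to show that the open sets $\{\Delta<\varepsilon\}$ are dense.

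The semigroups with generators
\begin{equation}\label{jump}
\rho\mapsto\lambda\Big(\sum_{j=1}^Na_j\rho a_j^\dagger-\rho\Big),\qquad\sum_{j=1}^Na_j^\dagger a_j=I,
\end{equation}
are dense in $\mathcal Q$. Indeed, $\exp(t(T_s-\id)/s)\to T_t$ as $s\downarrow0$ by Hille's formula, and a Kraus decomposition of $T_s$ may be truncated and completed by one further operator. So let $T$ have the generator \eqref{jump}. For a word $w=(j_1,\dots,j_k)$ put $a_w=a_{j_k}\cdots a_{j_1}$ and $q_w=e^{-\lambda t}(\lambda t)^k/k!$, and let
\[
m^0_t=\sum_wq_w\|a_w\Xi\|^2\,\delta_{[a_w\Xi]} .
\]
We shall construct $T^n\to T$ such that, for each dyadic $t$, the laws at time $t$ of all the unravellings of $T^n$ tend uniformly to $m^0_t$. This implies $\Delta(T^n)\to0$.

\emph{The approximating semigroups.} Let $\mathsf M$ be the finite set consisting of an idle state $o$ and the pairs $(j,k)$ with $1\le j\le N$ and $1\le k\le12j$. Give it the arrows
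\[
o\to(j,1)\to(j,2)\to\dots\to(j,12j)\to o .
\]
Define $\alpha:\mathsf M\to\mathbb A$ by $\alpha(o)=0$ and by the requirement that $\alpha(j,1),\dots,\alpha(j,12j)$ spell the string
\[
(x_1\,0)^j(x_2\,0)^j\cdots(x_6\,0)^j,
\]
where a power denotes repetition. For $n\in\mathbb N$ and $\Gamma>0$ consider on $\h\otimes\C^{\mathsf M}$ the bounded Lindblad generator with no Hamiltonian and with the operators
\[
\sqrt\lambda\,a_j\otimes|j,1\rangle\langle o|,\qquad
\sqrt n\,I\otimes|s'\rangle\langle s|\quad(s\to s',\ s\ne o),\qquad
\sqrt\Gamma\,I\otimes\sum_s\alpha(s)|s\rangle\langle s| .
\]
Let $\mathcal F_t$ be the Fock space over $[0,t]$ with one channel for each of these operators, and call the last one the signal channel. The Hudson--Parthasarathy evolution \cite{HP}, applied to the vacuum, gives isometries $V_t$ from $\h\otimes\C^{\mathsf M}$ to $\h\otimes\C^{\mathsf M}\otimes\mathcal F_t$. They dilate the semigroup and satisfy $V_{s+t}=V_tV_s$ under $\mathcal F_{s+t}=\mathcal F_s\otimes\mathcal F_t$.

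The photons of $V_t(\psi\otimes o)$ in the channels of the arrows record a path $\gamma$ in $\mathsf M$ starting at $o$. Solving the equation between the jumps, we find that the component at $\gamma$ is
\begin{equation}\label{path}
r(\gamma)^{1/2}\,a_{w(\gamma)}\psi\otimes\gamma(t)\otimes\mathrm{coh}\big(\sqrt\Gamma\,\alpha\circ\gamma\big),\qquad
r(\gamma)=\lambda^kn^le^{-\lambda u-n(t-u)} .
\end{equation}
Here $w(\gamma)$ lists the indices of the $k$ departures from $o$, $l$ is the number of the other jumps, $u$ is the time spent at $o$, and $\mathrm{coh}$ is a normalised coherent vector in the signal channel.

Since $\dim\h=\infty$, there are unitaries $U_n:\h\to\h\otimes\C^{\mathsf M}$ with $U_ne_i=e_i\otimes o$ for $i\le n$. Let $T^{n,\Gamma}\in\mathcal Q$ be the semigroup dilated by $V'_t=(U_n^\dagger\otimes I)V_tU_n$.

Fix $t>0$ and divide $[0,t]$ into $K$ equal \emph{slots}. Call a path \emph{regular} if it ends at $o$ and each of its sojourns, including the first and the last, contains two whole slots. A \emph{cell} $C$ consists of the regular paths with a given sequence of states and with given slots for the jumps. There are finitely many cells. Let $\chi_C\in\mathcal F_t$ have the component $r(\gamma)^{1/2}\mathrm{coh}(\sqrt\Gamma\,\alpha\circ\gamma)$ at $\gamma\in C$ and zero elsewhere. Let $\chi_w$ be the sum of the $\chi_C$ with word $w$. The $\chi_w$ are mutually orthogonal, and the norms of $\chi_C$ and $\chi_w$ do not depend on $\Gamma$.

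For $w=(j_1,\dots,j_k)$, as $K\to\infty$,
\[
\|\chi_w\|^2\to\mathbb E\Big[1_{Z<t}\,e^{-\lambda(t-Z)}\frac{(\lambda(t-Z))^k}{k!}\Big],
\]
where $Z$ is a sum of $12(j_1+\dots+j_k)$ independent exponential variables of rate $n$. The right side tends to $q_w$ as $n\to\infty$. So we can choose $K=K_n(t)$ such that $\|\chi_w\|^2\to q_w$ for every $w$. We claim that then
\begin{equation}\label{approx}
\Big\|V'_t\Xi-\sum_wa_w\Xi\otimes\chi_w\Big\|\le\varepsilon_n,\qquad
\sum_w\big|\|\chi_w\|^2-q_w\big|\,\|a_w\Xi\|^2\le\varepsilon_n,
\end{equation}
where $\varepsilon_n=\varepsilon_n(t)\to0$ is independent of $\Gamma$. The second estimate is Scheff\'e's lemma, since
\[
\sum_w\|\chi_w\|^2\|a_w\Xi\|^2\le1=\sum_wq_w\|a_w\Xi\|^2 .
\]
It also shows that the paths which are not regular contribute to $V_t(\Xi\otimes o)$ a vector whose norm tends to zero. Finally $U_n\Psi\to\Psi\otimes o$ for every $\Psi\in\mathcal H$. Replacing $U_n\Xi$ by $\Xi\otimes o$, and $U_n^\dagger(a_w\Xi\otimes o)$ by $a_w\Xi$, therefore causes an error which tends to zero, by the orthogonality of the $\chi_w$, the second estimate and dominated convergence. This proves \eqref{approx}.

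Taking the partial trace over $\mathcal F_t$ in \eqref{approx}, we see that the Choi operators of $T_t^{n,\Gamma_n}$ converge to that of $T_t$, for every $t$ and any sequence $\Gamma_n$. Thus $T_t^{n,\Gamma_n}\rho\to T_t\rho$ for all $\rho$. The resolvents then converge, and the Trotter--Kato theorem gives $T^{n,\Gamma_n}\to T$ in $\mathcal Q$.

\emph{Reading the signal.} Fix $n$ and $t$, and let $m$ be any unravelling of $T^{n,\Gamma}$. A random operator with law $m_u$ is a Stinespring operator for $T^{n,\Gamma}_u$. It therefore equals $(I\otimes W_u)V'_u$ for an isometry $W_u:\mathcal F_u\to L^2(\Omega_u)$. Here $W_u$ is first defined on the minimal subspace, and it is extended to $\mathcal F_u$ after adding to $\Omega_u$ countably many atoms on which the random operator is zero.

Divide each slot into $n_\Gamma=\lfloor\Gamma t/(K\tau)\rfloor$ intervals of length $\tau/\Gamma$ and one remaining interval. By \eqref{semi}, $m_t$ is the law of $(I\otimes W)V'_t$, where $W$ is the tensor product of the $W_u$ over all these intervals. Apply Lemma \ref{four} to the restriction of $W_{\tau/\Gamma}$ to the constant mode of the signal channel. This splits $\mathbb A$ into classes, and by stationarity the same classes serve for all the intervals.

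Let $C$ and $C'$ be cells with different words. We claim that there is a slot in which neither cell has a jump and in which their letters $\alpha$ lie in different classes. Suppose not. Each sojourn of $C$ contains two adjacent slots, and at most one of these contains a jump of $C'$, since $C'$ is regular. The same holds with the cells interchanged. So the slots which are free of jumps for both cells meet every sojourn of each. Consequently the sequences of classes visited along $C$ and along $C'$ coincide, once immediate repetitions are merged.

Delete the class of $0$ from this common sequence. The letters $x_i$ are always separated by zeros, so for a word $w$ what remains is the concatenation of the strings
\[
\mathsf c_1^{\,j}\,\mathsf c_2^{\,j}\cdots\mathsf c_l^{\,j},\qquad j=j_1,\dots,j_k,
\]
where $\mathsf c_1,\dots,\mathsf c_l$ lists the classes of $x_1,\dots,x_6$ with the class of $0$ omitted. The classes have at most three elements. Hence $l\ge4$ and the $\mathsf c_i$ are not all equal. If the initial run of equal symbols in $\mathsf c_1\cdots\mathsf c_l$ has length $l_0<l$, then the initial run of the concatenation has length exactly $l_0j_1$. This determines $j_1$, and by induction the whole of $w$. The two words are therefore equal, a contradiction which proves the claim.

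Over the slot just found, \eqref{path} shows that $\chi_C$ has $n_\Gamma$ tensor factors $\eta_\tau(\alpha)$ and $\chi_{C'}$ has $n_\Gamma$ tensor factors $\eta_\tau(\alpha')$, with $\alpha,\alpha'$ in different classes. Lemma \ref{four} for these factors and the Schwarz inequality for the rest give
\[
\int|W\chi_C|\,|W\chi_{C'}|\le\theta^{n_\Gamma}\|\chi_C\|\,\|\chi_{C'}\| .
\]
Put $f_w=W\chi_w$. The number of cells does not depend on $\Gamma$. Hence $\int|f_w||f_{w'}|\to0$ for $w\neq w'$ as $\Gamma\to\infty$, uniformly over all the unravellings.

\emph{Conclusion.} Let $f'_w$ equal $f_w$ where $w$ is the first word, in a fixed order, which maximises $|f_w|$, and let it be zero elsewhere. The $f'_w$ have disjoint supports, and
\[
\|f_w-f_w'\|^2\le\sum_{w'\ne w}\int|f_w||f_{w'}|\to0 .
\]
By \eqref{approx}, $(I\otimes W)V'_t\Xi$ is within $\varepsilon_n+o(1)$ of $\sum_wf'_w\,a_w\Xi$ in $L^2$. Because the supports are disjoint,
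\[
\int g\Big(\sum_wf_w'\,a_w\Xi\Big)=\sum_w\|f_w'\|^2\,g(a_w\Xi).
\]
So \eqref{lip} and the second estimate in \eqref{approx} give
\[
\limsup_{\Gamma\to\infty}\ \sup_m\beta(m_t,m_t^0)\le3\varepsilon_n(t),
\]
where $m$ runs over the unravellings of $T^{n,\Gamma}$. Choose $\Gamma_n$ so that the supremum is at most $3\varepsilon_n(t)+1/n$ for $t=t_1,\dots,t_n$. The semigroups $T^n=T^{n,\Gamma_n}$ have the required properties, and the first assertion follows.

Finally, let $T$ have only one unravelling, and let $J_t(\R^d)=T_t$. By Theorem \ref{exist}, $J$ has an unravelling, with laws $\widetilde m_t$ on $\R^d\times P$. Forgetting the output, we obtain an unravelling of $T$, so the marginal of $\widetilde m_t$ on $P$ is $m_t$. The disintegration $\widetilde m_t=k_t(\omega,\dd y)\,m_t(\dd\omega)$ and \eqref{choi} give \eqref{post}.
\end{proof}

\end{document}
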